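\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{open}[theorem]{Open problem}

\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\gen{\operatorname{gen}}
\newcommand\crs{\operatorname{cr}}
\newcommand\eps{\varepsilon}
\newcommand\Ftwo{\mathbb F_2}

\title[Comparing maps in large genus]
{Comparing maps in large genus: a proof of Negami's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two graphs embedded in the same closed surface can be superimposed, by applying a homeomorphism to one of them, so that the number of crossings is at most an absolute constant times the product of their numbers of edges. This was conjectured by Negami (2001), whose bound has an extra factor proportional to the genus. We prove the same for systems of arcs on surfaces with boundary, which solves a problem of Matou\v{s}ek, Sedgwick, Tancer and Wagner.

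It follows that every unicellular map of genus $g$ can be drawn with total length $O(g^2)$ on every hyperbolic surface of genus $g$ with systole bounded below, and this is optimal. The proof uses random walks on unicellular maps to cut each embedding into light and heavy pieces, and matches the light pieces of one with the heavy pieces of the other.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Maps and hyperbolic surfaces}
A map is a graph embedded in a surface with discs as faces, and it is \emph{unicellular} if there is only one face. In large genus, maps and hyperbolic surfaces have much in common. Janson and Louf \cite{JL} found that the short cycles of a random unicellular map have the same limit law as the short geodesics of a Weil--Petersson random surface \cite{MP19}, and they conjectured that the two models can be coupled so as to be close.

Here we study the deterministic side of this comparison. Two maps of the same genus, or a map and a hyperbolic surface, can be identified by a homeomorphism in infinitely many ways. How good is the best identification in the worst case? (We make no claim about the conjecture of \cite{JL}, which concerns a specially coupled pair.)

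\subsection{Joint crossing numbers}
Let $G_1$ and $G_2$ be graphs embedded in a closed surface. Their \emph{joint crossing number} is the least number of crossings of $G_1$ with $\varphi(G_2)$, over all homeomorphisms $\varphi$ for which the two graphs meet only in transverse crossings of edges. Negami \cite{Neg01} bounded it by $O(g\,|E(G_1)|\,|E(G_2)|)$ in genus $g$, and conjectured that the factor $g$ can be removed. His argument sends both graphs to a canonical system of loops, as in \cite{LPVV01}; see \cite{FHM24} for non-orientable surfaces. The problem is studied further in \cite{AB01,RS05}. To our knowledge, the dependence on $g$ has remained linear.

A version for curves on surfaces with boundary arose in algorithmic $3$-manifold topology \cite{MSTW16} and in the theory of graph minors \cite{GHR18}. For two systems of $m$ and $n$ curves, Matou\v{s}ek, Sedgwick, Tancer and Wagner \cite{MSTW16} obtained $O(mn)$ crossings on planar surfaces and $O((m+n)^4)$ in general, and left the true order open.

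Related questions concern the length of a decomposition of a surface. Guth, Parlier and Young \cite{GPY11} proved superlinear lower bounds for pants decompositions, and these were extended in \cite{CHM15} to maps of a prescribed type. Recently Parlier \cite{Par26} found pants decompositions and cut systems of total length $g^{3/2}$, up to logarithmic factors, on all closed hyperbolic surfaces. In his results the map to be drawn is not prescribed.

\subsection{Our results}
Let $\beta(G)\le|E(G)|$ denote the first Betti number of a graph $G$.

\begin{theorem}\label{TN}
There is an absolute constant $C$ such that any two graphs $G_1,G_2$ embedded in a closed connected surface, orientable or not, have joint crossing number at most $C\beta(G_1)\beta(G_2)$.
\end{theorem}

This follows from the version with boundary.

\begin{theorem}\label{TA}
There is an absolute constant $C$ with the following property. Let $S$ be a compact connected surface with boundary, orientable or not. Let $\cA$ be a family of $m$ disjoint arcs and $\cB$ a family of $n$ disjoint arcs in $S$, with all endpoints distinct and on $\partial S$. Then there is a homeomorphism $\varphi$ of $S$, fixing $\partial S$ pointwise, such that $\cA$ and $\varphi(\cB)$ cross at most $Cmn$ times.
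\end{theorem}

The order $mn$ is needed already for horizontal and vertical chords of a square. For the objects compared in \cite{JL} we obtain the following.

\begin{corollary}\label{CH}
For every $s>0$ there is a constant $C_s$ such that every unicellular map of genus $g$ can be drawn with total length at most $C_sg^2$ on every closed hyperbolic surface of genus $g$ and systole at least $s$.
\end{corollary}

Negami's bound gives $g^3$ here, and the order $g^2$ cannot be improved (Remark~\ref{Rsharp}). By \cite{MP19}, the assumption on the systole holds for a Weil--Petersson random surface with probability close to $1$ if $s$ is small. The worst case is not expected to be typical.

\begin{open}
What is the order of the joint crossing number of two independent uniform cubic unicellular maps of genus $g$?
\end{open}

\subsection{The idea of the proof}
Cut the surface into pieces of genus about $\eps g$, once for $\cA$ and once for $\cB$, match the pieces, and use induction. A simple sweep does this at the price of multiplying the number of arcs by about $\eps^{-1/2}$. A typical piece then contains $\eps^{1/2}m$ or $\eps^{1/2}n$ arcs, and the sum of the products over the $1/\eps$ matched pairs is about $mn$. So the induction is exactly critical, and it loses a factor at every level.

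To gain, we make the pieces unequal. We extract half of the genus in pieces that are $\lambda$ times lighter than those of the sweep. This makes the other half heavier by a factor $\lambda^\theta$, where $\theta$ is close to
\[
e^{2/3}-1=0.947\ldots<1.
\]
Matching light pieces for $\cA$ with heavy pieces for $\cB$, and conversely, turns the induction into a contraction.

\subsection{Structure of the paper}
Section~\ref{Sdef} contains definitions and two elementary lemmas. The sweep is described in Section~\ref{Ssweep}. In Section~\ref{Sshort} we find short subgraphs of large genus in any unicellular map; these give the light pieces. The theorems are proved in Section~\ref{Scross}.

\subsection*{Index of notations}
\begin{itemize}
\item $\cA,\cB$: arc systems; $\crs(\cA,\cB)$: their least number of crossings.
\item $w(P)$: the number of arcs of a given system in a subsurface $P$.
\item $\gen(H)$, $\ell(H)$: the genus and the length of a subgraph $H$.
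\item $\Gamma$: a cubic unicellular map; $K$: the cubic graph of Lemma~\ref{Lker}.
\item $a$: a large integer, with $\lambda=2^a$ and $\eps=2^{-4a}$.
\item $\Phi(g)$: the best constant in Theorem~\ref{TA} for one boundary component and genus at most $g$.
\end{itemize}

\section{Definitions and notations}\label{Sdef}

\subsection{Conventions}
Surfaces are compact, and oriented until Section~\ref{SSall}. Curves are in general position. Homology has coefficients in $\Ftwo$. The letter $C$ denotes absolute constants, and $C_R$, $C_a$ denote constants that depend on the subscript only. Their values may change from line to line.

\subsection{Arc systems and pieces}
An \emph{arc system} is a finite family of disjoint simple arcs that meet the boundary exactly in their endpoints. For two systems with distinct endpoints, $\crs(\cA,\cB)$ is the least number of crossings of $\cA$ with $\varphi(\cB)$, over homeomorphisms $\varphi$ fixing the boundary pointwise.

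Fix an arc system $\cA$ in $S$. It induces an arc system in every subsurface $P$, and the \emph{weight} $w(P)$ is the number of arcs of this system. A \emph{piece} is a connected surface with exactly one boundary component. Pieces contained in $S$ are always taken in the interior.

\subsection{Spines}
Let $H$ be a graph drawn in $S$. Its \emph{faces} are the boundary components of a regular neighbourhood, and its \emph{genus} $\gen(H)$ is the total genus of this neighbourhood. Thus $2\gen(H)$ is the rank of the intersection form on $H_1(H)$. The genus does not increase when edges are deleted or contracted. We call $H$ unicellular if it is connected and has one face; the intersection form is then non-degenerate.

Let $S$ be connected with boundary. Add arcs to $\cA$ until they cut $S$ into discs, and take the dual graph. This is a \emph{spine}: a deformation retract of $S$ that crosses each arc of $\cA$ at most once. The \emph{length} $\ell(e)$ of an edge is the number of arcs of $\cA$ that it crosses, and lengths of subgraphs are defined by summation.

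A piece of genus $g\ge1$ has a cubic spine. To see this, ignore the arcs of $\cA$ that are parallel to the boundary, keep one arc from each parallel class of the others, and complete these to a family cutting $S$ into hexagons. The dual graph is a cubic unicellular map with $6g-3$ edges and total length at most $w(S)$.

\subsection{Two elementary lemmas}

\begin{lemma}\label{Lpiece}
Let $S$ be connected with boundary.
\begin{enumerate}
\item[(i)] If $H$ is a connected subgraph of a spine and $0\le h\le\gen(H)$, then $S$ contains a piece of genus $h$ and weight at most $\ell(H)$. In particular, $S$ contains pieces of every genus up to its own, of weight at most $w(S)$.
\item[(ii)] Removing disjoint pieces $P_i$ from $S$ leaves a connected surface. The genus decreases by $\sum_i\gen(P_i)$ and the weight increases by $\sum_iw(P_i)$.
\item[(iii)] If $S$ is a piece of genus $h_1+\dots+h_r$, then it contains disjoint pieces of genera $h_1,\dots,h_r$, each of weight at most $2w(S)$.
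\end{enumerate}
\end{lemma}

\begin{proof}
Deleting an edge that lies between two different faces preserves connectivity and genus, so $H$ has a unicellular subgraph of the same genus. In a unicellular graph of positive genus, delete an edge that is not a bridge, and then an edge between the two resulting faces. The graph is again unicellular, and its genus has decreased by one. This gives nested unicellular subgraphs of all genera, and their neighbourhoods prove (i). Part (ii) is clear.

For (iii), apply this to a whole spine, and take nested neighbourhoods $P_0\supset\dots\supset P_r$, where $P_i$ has genus $h_{i+1}+\dots+h_r$. Each arc meets each $P_i$ in at most one subarc. Hence the surface between $P_{i-1}$ and $P_i$ has genus $h_i$ and weight at most $2w(S)$. Now use (i).
\end{proof}

The next lemma is the standard bound for a fixed surface; cf.\ \cite{Neg01,MSTW16}.

\begin{lemma}\label{Lbase}
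If $S$ is connected, of genus $g$ and with $b\ge1$ boundary components, then $\crs(\cA,\cB)\le C_{g,b}|\cA|\,|\cB|$.
\end{lemma}

\begin{proof}
In a disc, both systems can be straightened to chords. Otherwise fix two generic boundary points $p,q$, on different components if $b\ge2$. There is a non-separating arc $\alpha$ from $p$ to $q$ that crosses each arc of $\cA$ at most $C$ times. Indeed, if $b\ge2$, join the two components by a simple path in a spine. If $b=1$, take an arc dual to an edge of the spine that is not a bridge. In both cases, slide the ends along the boundary to $p$ and $q$.

Choose $\alpha'$ in the same way for $\cB$. By the classification of surfaces, a homeomorphism fixing $\partial S$ takes $\alpha'$ to $\alpha$. Cutting along $\alpha$ increases the Euler characteristic and multiplies the numbers of arcs by at most a constant, so we conclude by induction.
\end{proof}

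\section{Sweeping a piece}\label{Ssweep}

We repeatedly cut along arcs, as in the classical proofs of Bers' theorem \cite{Bus92}, but at each step we only use arcs with both ends in a small part of the boundary. Two chords of a circle are \emph{linked} if their ends alternate. Only Proposition~\ref{Psweep} is used later.

\begin{lemma}\label{Lparts}
Let a circle be divided into at most $R$ open intervals, and let $F$ be a set of pairwise unlinked chords with ends in these intervals. Then the intervals can be subdivided, and the subintervals grouped into at most $7R$ \emph{parts}, so that each part consists of one or two subintervals and each chord of $F$ has both ends in the same part.
\end{lemma}

\begin{proof}
The pairs of distinct intervals joined by a chord form an outerplanar graph, so there are at most $2R$ such pairs. For each pair $\{I,I'\}$, let the smallest subintervals of $I$ and $I'$ that contain the ends of these chords form a part. Since the chords are unlinked, any other chord with an end in this part has both ends in it. What remains is a union of at most $5R$ subintervals, each of which we take as a part. A chord with both ends in $I$ cannot enclose the end of a chord that leaves $I$, so it lies in one part.
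\end{proof}

\begin{proposition}\label{Psweep}
Let $S$ be a piece of genus $h$ and weight $w$, and let $R\ge1$ be an integer. Then $S$ contains at most $C_R$ disjoint pieces, each of genus at most $\lceil h/R^2\rceil$, with total genus at least $h-C_R$ and total weight at most $CwR\log(2R)$.
\end{proposition}

\begin{proof}
Choose a spanning tree of a spine. For each of the $2h$ other edges, choose a dual arc disjoint from $\cA$. We call these arcs \emph{chords}; they cut $S$ into a disc. For a set $J$ of chords, the homology of $\partial S\cup J$ modulo the class of $\partial S$ is $\Ftwo^J$, and the intersection form is the matrix recording which chords are linked. If we remove a thin neighbourhood of $\partial S$ and of two linked chords, we are left with a piece of genus $h-1$ and weight $w$, which the remaining chords cut into a disc.

We shrink $S$ step by step, keeping its name. Each remaining chord is either \emph{free} or \emph{held}, and no two held chords are linked. Initially all chords are free.

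\smallskip
\emph{One step.}
Let $F$ be the set of held chords, and let $\nu$ be the number of free ones. Divide $\partial S$ into at most $R$ open intervals, each containing at most $2w/R$ endpoints of $\cA$. (If $w>0$, use endpoints of $\cA$ as dividing points.) Apply Lemma~\ref{Lparts}. Some two parts, possibly equal, contain both ends of at least $\nu/(49R^2)$ free chords. Let $N$ consist of $\lceil\nu/(49R^2)\rceil$ of these chords, and let $U$ be the union of the two parts. Thus $U$ consists of at most four intervals, which we take to be disjoint, and it contains at most $8w/R$ endpoints of $\cA$.

Remove linked pairs of chords of $F\cup N$, one pair after another, until the remaining chords of $F\cup N$ are pairwise unlinked on the new boundary. These remaining chords are the new held chords. Let $J$ be the set of removed chords. The genus of $S$ has decreased by $|J|/2$, and the linking matrix of $J$ on the old boundary is non-singular. Since $J\cap F$ spans an isotropic subspace, $|J|\le2|N|$.

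Let $J'$ be the set of chords of $J$ with ends in $U$, and let $P$ be a thin neighbourhood of $U\cup J'$ inside the removed region. Then $w(P)\le8w/R$. We claim that
\begin{equation}\label{eloss}
|J|/2-6\le\gen(P)\le|N|.
\end{equation}
The upper bound is clear. A chord of $J\setminus J'$ belongs to $F$ and has both ends outside $U$. It is not linked to any chord of $F$, and its linking with $N$ is a linear function of the way it splits the four intervals of $U$ in two. Hence the rows of $J\setminus J'$ span a space of dimension at most $3$, and $|J\setminus J'|\le3$. The image of $H_1(P)$ in $\Ftwo^J$ consists of the subsets of $J'$ with an even number of ends in each interval. It thus has codimension at most $6$, and the form has rank at least $|J|-12$ on it. This proves \eqref{eloss}.

By Lemma~\ref{Lpiece}(i), we may replace each of the at most four components of $P$ by a piece of the same genus and no larger weight.

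\smallskip
\emph{Conclusion.}
After at most $CR^2\log(2R)$ steps, at most $h/R^2$ chords are free. The held chords span an isotropic subspace, so they are at most half of the remaining chords. Hence what remains of $S$ has genus at most $h/R^2$, and we take it as the last piece. The result follows by summing \eqref{eloss} and the bound $w(P)\le 8w/R$ over all steps.
\end{proof}

\section{Short subgraphs of unicellular maps}\label{Sshort}

This section proves the following proposition; its lemmas are not used elsewhere.

\begin{proposition}\label{Pshort}
There is $t_0$ such that the following holds for every integer $t\ge t_0$ and all sufficiently large $g$. Let $\Gamma$ be a cubic unicellular map of genus $g$, with non-negative edge lengths whose sum is at most $W>0$. Then $\Gamma$ has a connected subgraph $H$ with
\[
1\le\gen(H)\le2^{-t}g
\qquad\text{and}\qquad
\ell(H)\le1.01\,\frac{tW}{3g}\,\gen(H).
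\]
\end{proposition}

The constant has a simple meaning. The mean edge length is about $W/(6g)$. In a cubic graph that looks like a tree, a path of about $t$ edges reaches a random set of density $2^{-t}$, and two such paths make a handle. Short cycles may force longer paths. We shall see that this is compensated, because a path crossing a short cycle makes a handle by itself.

\subsection{Parameters}
Fix a small absolute constant $\eta$ such that $M:=1/\eta$ is an integer. Then take $\kappa$ large in terms of $\eta$, then $t$ large, and finally $g$ large. Constants $C_1,c_1>0$ may depend on $\eta$ and $\kappa$, and ``bounded'' has the same meaning. The notation $o(1)$ refers to $t\to\infty$, and constants in $O(\eta)$ are absolute. Put
\[
L:=\lceil(1+5\eta)t\rceil,\qquad\sigma:=\lceil\sqrt L\rceil .
\]

Suppose that the proposition fails for $\Gamma$. Rescale so that $W=6g$, and then add $\eta$ to the length of each edge. The total length is now at most $6g(1+\eta)$. Summing over components, we see that every subgraph $H$ with $\gen(H)\le2^{-t}g$ satisfies
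\begin{equation}\label{estar}
\ell(H)\ge2.02\,t\,\gen(H).
\end{equation}
We shall contradict this. \emph{Distance} always means the number of edges of a shortest path in $\Gamma$.

\subsection{Removing short cycles and long edges}
Let $\Gamma_1$ be a maximal spanning subgraph without cycles of length at most $\kappa$ (a greedy spanner \cite{ADDJS93}). It is connected. Each of the, say, $f$ edges outside $\Gamma_1$ forms a cycle of length at most $\kappa$ with a path in $\Gamma_1$. We fix one such cycle for each of these edges, and call these $f$ cycles \emph{short}. They have boundedly many vertices. Let $Z$ be their span, so that $H_1(\Gamma)=Z\oplus H_1(\Gamma_1)$.

If two short cycles had odd intersection number, their union would violate \eqref{estar}. Hence $Z$ is isotropic. Since the form on $H_1(\Gamma)$ is non-degenerate, the induced map $H_1(\Gamma_1)\to Z^*$ is onto, and so
\begin{equation}\label{eperp}
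\dim\bigl(Z^\perp\cap H_1(\Gamma_1)\bigr)=2g-2f.
\end{equation}
In particular, $f\le g$.

\begin{lemma}\label{Lker}
The graph $\Gamma_1$ contains a subdivision of a simple cubic graph $K$, whose edges have length at most $M$ and whose number $v$ of vertices satisfies
\[
v/2\ge2g-1-f-7\eta g .
\]
In particular, $g\le v\le4g$.
\end{lemma}

\begin{proof}
Repeatedly delete vertices of degree at most one, components that are cycles, and maximal paths of length more than $M$ whose inner vertices have degree two. The number of edges minus the number of vertices starts at $2g-1-f$. It decreases only in the last operation, and then by one, and this happens at most $7g/M$ times. At the end it equals $v/2$. The graph $K$ is simple because its cycles have more than $\kappa/M$ edges.
\end{proof}

\subsection{Counting walks}
A \emph{walk} is a non-backtracking walk in $K$. We also view it as a walk in $\Gamma$, where each step traverses boundedly many edges. Let $N_s(x,y)$ be the number of walks of $s$ steps from $x$ to $y$.

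\begin{lemma}\label{Lgrowth}
For every vertex $x$ of $K$ and every $s\le L$,
\[
\sum_yN_s(x,y)^2\le C_12^{(1+\eta)s}.
\]
\end{lemma}

\begin{proof}
Let $B$ be the subgraph of $K$ induced by the vertices within $L$ steps of $x$. Consider a connected subgraph of $B$ that has $e$ edges and contains a cycle. Its length is at most $Me$. Each of its faces contains a cycle, so it has at most $2Me/\kappa$ faces. By \eqref{estar}, its genus is at most $Me/(2t)$. By Euler's formula, it has at least $(1-\delta)e$ vertices, where $\delta:=M/t+2M/\kappa$ is as small as we wish.

Thus every subgraph of $B$ has at most $1+2\delta$ times as many edges as vertices. By Hall's theorem in its fractional form, each edge can be shared between its two ends so that every vertex receives at most $1+2\delta$ in total. We bound the spectral radius as in \cite{Hay06,DM10}. If an edge $yz$ gives the share $r$ to $y$ and $1-r$ to $z$, then $(1+r)(2-r)\ge2$, so for every real vector $\xi$,
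\[
2|\xi_y\xi_z|\le\frac{1+r}{\sqrt2}\,\xi_y^2+\frac{2-r}{\sqrt2}\,\xi_z^2 .
\]
Summing over the edges shows that the adjacency matrix $A$ of $B$ has norm at most $(4+2\delta)/\sqrt2$.

For $s\le L$ we have $N_s(x,y)=q_s(A)_{xy}$, where $q_1(X)=X$, $q_2(X)=X^2-3$ and $q_{s+1}=Xq_s-2q_{s-1}$. If $|X|\le(4+2\delta)/\sqrt2$, the characteristic roots of this recursion have modulus at most $\sqrt2+O(\sqrt\delta)$. Hence $\|q_s(A)\|\le C_12^{(1+\eta)s/2}$ when $\delta$ is small enough.
\end{proof}

Let $X_0,\dots,X_L$ be a uniformly random walk of $L$ steps. Each of its steps is a uniformly random directed edge of $K$, and its law is invariant under reversal. Lemma~\ref{Lgrowth} has two immediate consequences, valid conditionally on the walk up to any time $i$.
\begin{enumerate}
\item[(W1)] The walk is at a given vertex at time $i+s$ with probability at most $C_12^{-s/3}$.
\item[(W2)] If a set $Y$ of vertices of $\Gamma$ is at distance at least $d$ from $X_i$, then the rest of the walk meets $Y$ with probability at most $C_1|Y|2^{-c_1d}$.
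\end{enumerate}
We call a walk of $L$ steps \emph{regular} if the following hold.
\begin{enumerate}
\item[(R1)] From time $\sigma$ on it stays at distance at least $\sigma/10$ from $X_0$, and up to time $L-\sigma$ it stays at distance at least $\sigma/10$ from $X_L$.
\item[(R2)] Its first $\sigma$ steps and its last $\sigma$ steps have no common vertex.
\item[(R3)] $N_L(X_0,X_L)\le2^{2\eta L}$.
\end{enumerate}
The random walk is regular with probability $1-o(1)$. For (R1) and (R2) this follows from (W1), as a ball of radius $d$ has at most $3\cdot2^d$ vertices. For (R3) use Markov's inequality, since Lemma~\ref{Lgrowth} shows that $N_L(X_0,X_L)$ has mean at most $C_12^{\eta L}$.

\subsection{Crossing short cycles}
Push a short cycle $z$ slightly to its left, and let $c_z(\omega)\in\Ftwo$ be the number of times that a walk $\omega$ crosses this curve. Then $c_z$ is additive, it vanishes on walks that avoid $z$, and on closed walks it is the intersection number with $z$. A \emph{partner} of a regular walk $\omega$ is a short cycle $z$, at distance at least $\sigma/20$ from both ends of $\omega$, with $c_z(\omega)=1$.

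\begin{lemma}\label{Lpartner}
There is $u\in[0,1]$ such that
\begin{equation}\label{euv}
(1+u)v\ge4g(1-24\eta),
\end{equation}
and the random walk is regular and has a partner with probability at least $u-3\eta$.
\end{lemma}

\begin{proof}
By (W2) there is a bounded $d_0$ such that, from any vertex at distance at least $d_0$ from a short cycle $z$, the rest of the walk meets $z$ with probability at most $\eta$. We call such vertices \emph{far} from $z$. Only boundedly many vertices are not far from $z$.

Let $U_s$ be the set of directed edges $e$ of $K$ with the following property: for some short cycle $z$, the edge $e$ has two continuations of at most $s$ steps (possibly empty) that end far from $z$ and have different values of $c_z$. Then $U_s\subseteq U_{s+1}$, and every predecessor of an edge of $U_s$ belongs to $U_{s+1}$.

There is a bounded $s_1$ such that every cycle of $K$ that is not in $Z^\perp$ has a directed edge in $U_{s_1}$. Indeed, let the cycle have odd intersection with $z$. If it has vertices far from $z$, these cut it into stretches with boundedly many steps, and one stretch has $c_z=1$. This stretch and the empty walk are two continuations of the preceding edge. If it has no far vertex, it has boundedly many edges. By (W1), any of its directed edges has a bounded continuation ending far from $z$. Going once around the cycle first gives the second continuation.

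There are $3v$ directed edges, so we may choose $s\in[s_1,s_1+M]$ with $|U_{s+1}\setminus U_s|\le3\eta v$. Put $u:=|U_s|/(3v)$.

\smallskip
\emph{Proof of \eqref{euv}.}
For a vertex $x$, let $n^+(x)$ be the number of its outgoing edges in $U_s$, and $n^-(x)$ the number of its incoming edges in $U_{s+1}$. If $n^+(x)=1$ then $n^-(x)\ge2$, and if $n^+(x)\ge2$ then $n^-(x)=3$. Moreover, $\sum_x(n^-(x)-n^+(x))\le3\eta v$. Hence at most $3\eta v$ vertices have $n^+\in\{1,2\}$, and the set $V_0:=\{n^+=0\}$ has at least $(1-u-3\eta)v$ elements. At most $9\eta v$ edges join $V_0$ to $\{n^+\in\{1,2\}\}$, and at most $3\eta v$ join it to $\{n^+=3\}$.

The subgraph induced by $V_0$ therefore has Betti number at least $(1-u)v/2-8\eta v$. None of its directed edges lies in $U_s$, so its homology lies in $Z^\perp$. By \eqref{eperp} and Lemma~\ref{Lker},
\[
\frac{(1+u)v}2=v-\frac{(1-u)v}2\ge v-(2g-2f)-8\eta v\ge2g-46\eta g-2,
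\]
which gives \eqref{euv}.

\smallskip
\emph{Finding a partner.}
Let $T$ be the first time $i\in[\sigma,L-\sigma]$ for which some short cycle $z$ is far from $X_i$, is at distance at least $\sigma/20$ from $X_0$, and has $c_z(X_0,\dots,X_i)=1$. Let $T=\infty$ if there is no such time.

Call a time $i\in[\sigma,L-\sigma-s]$ an \emph{opportunity} if the $i$th step lies in $U_s$ and $X_i$ is at distance at least $\sigma/10$ from $X_0$. At an opportunity, the cycle $z$ in the definition of $U_s$ is at bounded distance from $X_i$, and one of the two continuations makes the total value of $c_z$ odd. So $T\le i+s$ with conditional probability at least $2^{-s}$.

The expected number of opportunities is $(u-o(1))L$. Hence there are at least $\eta L$ of them with probability at least $u-\eta-o(1)$. The probability that there are so many and still $T=\infty$ is at most $(1-2^{-s})^{\lfloor\eta L/(s+1)\rfloor}=o(1)$. Thus $T<\infty$ with probability at least $u-\eta-o(1)$.

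After time $T$, the walk meets the corresponding cycle $z$ with probability at most $\eta$. If it does not, and it is regular, then $z$ is a partner. Indeed, the walk met $z$ by time $L-\sigma$, so $z$ is at distance at least $\sigma/20$ from $X_L$ by (R1).
\end{proof}

\subsection{A random subgraph}

\begin{proof}[Proof of Proposition~\ref{Pshort}]
Put $q:=2^{-3\eta L}$ and $p:=M/(3\cdot2^{L-1}q)$. Declare each vertex of $K$ a \emph{centre} with probability $p$. Then \emph{select}, with probability $q$, each unoriented regular walk whose two ends are centres. All these choices are independent. The selected walks are the edges of a multigraph on the centres. Fix one partner for each regular walk that has one, and put
\[
N:=\tfrac12\,v\cdot3\cdot2^{L-1}p^2q=\tfrac12Mpv .
\]
In expectation there are $2\eta N$ centres and $(1-o(1))N$ selected walks, and at least $(u-3\eta)N$ selected walks have a partner. The expected total length of the selected walks is at most $NL\cdot6g(1+\eta)/(3v/2)$.

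Call a selected walk $\omega$ \emph{good} if the following hold.
\begin{enumerate}
\item[(G1)] Another selected walk can meet $\omega$ only if the two have a common end, and then only within the $\sigma$ steps of $\omega$ next to that end. No other selected walk meets the partner of $\omega$.
\item[(G2)] In the multigraph, $\omega$ lies on no cycle with at most $M$ edges.
\end{enumerate}
Given that $\omega$ is selected, it is good with probability $1-o(1)$. To see this, we count the possible violations in expectation.
\begin{itemize}
\item At most $C_1L^22^L$ walks meet $\omega$ or its partner. Those with no end in common with $\omega$ contribute at most $C_1L^22^Lp^2q\le C_1L^2p=o(1)$.
\item Let $x$ be an end of $\omega$. The partner, and the part of $\omega$ more than $\sigma$ steps from $x$, are at distance at least $\sigma/20$ from $x$. By (W2), the walks whose only common end with $\omega$ is $x$ contribute at most $C_1ML2^{-c_1\sigma}=o(1)$.
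\item By (R3), the expected number of cycles through $\omega$ with $j$ further centres is at most $M^jq2^{2\eta L}=o(1)$ for each $j\le M$. The case $j=0$ covers the walks with the same two ends as $\omega$.
\end{itemize}

For fixed $t$, each of the quantities above is a sum of $O(g)$ uniformly bounded variables, each of which depends only on choices made within a fixed distance. So its variance is $O(g)$, while $N$ is of order $g$. Hence, for large $g$, there is an outcome with at most $3\eta N$ centres, with $N_1$ good walks that have a partner and $N_0$ good walks that do not, where
\begin{equation}\label{ecount}
N_1\ge(u-4\eta)N,\qquad(1-\eta)N\le N_0+N_1\le(1+\eta)N,
\end{equation}
and with total length of the selected walks at most $(1+\eta)^2\,4gLN/v$. Let $H$ be the union of the good walks and their partners. By \eqref{euv},
\begin{equation}\label{elength}
\ell(H)\le(1+\eta)^2\frac{4gLN}{v}+2\kappa N\le(1+O(\eta))(1+u)tN .
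\end{equation}

It remains to estimate the genus. Let $H_0$ be the union of the good walks without a partner. For each centre, take the union of the first $\sigma$ steps of those walks that start there. By (G1) and (R2), these connected sets are disjoint, and the walks contain disjoint paths joining them. So the corresponding multigraph, which has $N_0$ edges, is a minor of $H_0$. By (G2), each of its faces in a component with a cycle has more than $M$ edges. Euler's formula gives
\[
2\gen(H_0)\ge(1-2\eta)N_0-3\eta N .
\]

Every cycle of the multigraph of all good walks gives a closed walk in $H$. By (G1), its intersection number with the partner of $\omega$ is $1$ if it uses $\omega$, and $0$ otherwise. This pairing has rank at least $N_1$ minus the number of centres. So there are partners $z_1,\dots,z_r$ and classes $y_1,\dots,y_r\in H_1(H)$, with $r\ge N_1-3\eta N$, such that $y_i\cdot z_j=\delta_{ij}$.

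The $z_i$ are orthogonal to each other, since $Z$ is isotropic, and to $H_1(H_0)$, by (G1). Hence the intersection form is non-degenerate on the span of the $z_i$, the $y_i$, and a maximal non-degenerate subspace of $H_1(H_0)$. Using \eqref{ecount}, we obtain
\begin{equation}\label{egenus}
\gen(H)\ge r+\gen(H_0)\ge\Bigl(\frac{1+u}2-O(\eta)\Bigr)N .
\end{equation}
On the other hand, $\gen(H)$ is at most the number of edges of $H$, so
\[
\gen(H)\le C_1LN\le C_1L2^{-(1-3\eta)L}g\le2^{-t}g .
\]
By \eqref{elength} and \eqref{egenus}, $\ell(H)\le(2+O(\eta))\,t\gen(H)$. For small $\eta$ this contradicts \eqref{estar}.
\end{proof}

\section{Crossings}\label{Scross}

\subsection{Light and heavy pieces}

\begin{proposition}\label{Plh}
Let $a$ be a large integer, let $\eps:=2^{-4a}$, and let $g$ be large in terms of $a$. There is an integer $g_0$, depending only on $g$ and $a$, with $g/2-C_a\le g_0\le g/2$, such that the following holds. Every piece $S$ of genus $g$ and weight $w\ge1$ contains at most $C_a$ disjoint pieces, each of genus at most $2\eps g$, which are divided into a \emph{light} and a \emph{heavy} family. Each family has total genus $g_0$, and their total weights are at most
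\[
Ca^22^aw\qquad\text{and}\qquad Ca2^{2.97a}w,
\]
respectively.
\end{proposition}

\begin{proof}
\emph{Extracting half of the genus.}
We construct nested pieces $S_1=S\supset S_2\supset\cdots$, where $S_j$ has genus $g_j$ and weight at most $W_j$, with $W_1=w$. Put
\[
u_j:=a+\log_2(W_j/w),\qquad t_j:=\lceil2u_j\rceil .
\]
While $g_j>\lceil g/2\rceil$, apply Proposition~\ref{Pshort} with $t=t_j$ to a cubic spine of $S_j$. Let $h_j$ be the genus of the resulting subgraph, and put
\[
W_{j+1}:=W_j\Bigl(1+\frac{1.01\,t_jh_j}{3g_j}\Bigr).
\]
By Lemma~\ref{Lpiece}(i), $S_j$ contains a piece $P_j$ of genus $\min(h_j,\,g_j-\lceil g/2\rceil)$ and weight at most $W_{j+1}-W_j$. By parts (i) and (ii) of the same lemma, the complement of $P_j$ contains a piece $S_{j+1}$ of genus $g_j-\gen(P_j)$ and weight at most $W_{j+1}$.

From the definitions,
\[
\ln\frac{u_{j+1}}{u_j}\le\frac{u_{j+1}-u_j}{u_j}\le\frac{1.01\,(2+1/a)}{3\ln2}\cdot\frac{h_j}{g_j}.
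\]
We have $h_j/g_j\le\ln(g_j/g_{j+1})$ in every step but the last, and $h_j/g_j\le2^{-2a}$ always. So $\sum_jh_j/g_j\le\ln2+2^{-2a}$. Since $e^{2.02/3}<1.961$, it follows for large $a$ that
\begin{equation}\label{eu}
u_j\le1.97a\qquad\text{and}\qquad W_j\le2^{0.97a}w
\end{equation}
throughout. In particular $t_j\le4a$, so Proposition~\ref{Pshort} is used for only finitely many values of $t$, and it does apply when $g$ is large. Moreover,
\begin{equation}\label{ePj}
\gen(P_j)\le2^{-2u_j}g,\qquad w(P_j)\le4a\,2^{u_j-a}w\,\frac{h_j}g,\qquad\sum_jh_j\le g .
\end{equation}
Let $S'$ be the last of the $S_j$. It has genus $\lceil g/2\rceil$ and weight at most $2^{0.97a}w$.

\smallskip
\emph{The light family.}
At most $1/\eps$ of the $P_j$ have genus larger than $\eps g$.Apply Proposition~\ref{Psweep} to each of them, with $R=\lceil2^{2a-u_j}\rceil$. By \eqref{ePj}, the resulting pieces have genus at most $\lceil\eps g\rceil$ and total weight at most
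\[
\sum_jCa2^{2a-u_j}\cdot4a2^{u_j-a}w\,\frac{h_j}g\le Ca^22^aw .
\]
There are at most $C_a$ of them, and at most $C_a$ genus is lost.

The other $P_j$ may be numerous, so we group them. The complement of $S'$ and of all the $P_j$ is connected, and has weight at most $2^{1+0.97a}w$ by Lemma~\ref{Lpiece}(ii). Take a spanning tree of a spine of this complement. The boundary of a thin neighbourhood of the tree is a circle that crosses each arc at most twice, and each small $P_j$ can be joined to this circle by a path crossing no arc, these paths being disjoint.

Cut the circle into at most $1/\eps+1$ segments, so that the pieces attached to each segment have total genus at most $2\eps g$. A neighbourhood of a segment with its paths and pieces is again a piece. The total weight of these new pieces is at most $C2^aw$. Together with the pieces of the first paragraph, they form the light family.

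\smallskip
\emph{The heavy family.}
Apply Proposition~\ref{Psweep} to $S'$ with $R=2^{2a}$. This gives at most $C_a$ pieces, each of genus at most $\lceil\eps g\rceil$, with total weight at most $Ca2^{2a}\cdot2^{0.97a}w$.

Both families have total genus at least $g_0:=\lfloor g/2\rfloor-C_a$, for a suitable integer $C_a$. By Lemma~\ref{Lpiece}(i), we can reduce both totals to exactly $g_0$ without increasing any weight.
\end{proof}

\subsection{Finishing the proof for one boundary component}
Let $\Phi(g)$ be the least constant such that $\crs(\cA,\cB)\le\Phi(g)|\cA|\,|\cB|$ on all pieces of genus at most $g$. It is finite by Lemma~\ref{Lbase}.

\begin{proposition}\label{PPhi}
The function $\Phi$ is bounded.
\end{proposition}

\begin{proof}
Fix a large $a$, and let $S$ be a piece of large genus $g$, with systems $\cA$ and $\cB$ of $m\ge1$ and $n\ge1$ arcs. Apply Proposition~\ref{Plh} separately to the two systems. We write $w_\cA$ and $w_\cB$ for the two weights.

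Represent the light pieces for $\cA$ by consecutive intervals of $\mathbb Z/g_0\mathbb Z$, with sizes equal to their genera. Do the same with the heavy pieces for $\cB$, and rotate this second partition uniformly at random. Two given intervals meet with probability at most $4\eps g/g_0\le10\eps$. Whenever two intervals have $h\ge1$ common points, we take a piece of genus $h$ in each of the two corresponding pieces, and match these. By Lemma~\ref{Lpiece}(iii), the new pieces can be chosen disjoint, each with at most twice the weight of the piece containing it. Treat the heavy pieces for $\cA$ and the light pieces for $\cB$ in the same way.

We obtain disjoint pieces $P_1,\dots,P_r$, and disjoint pieces $Q_1,\dots,Q_r$, with $r\le C_a$ and $\gen(P_i)=\gen(Q_i)<g$. The expectation of $\sum_iw_\cA(P_i)\,w_\cB(Q_i)$ is at most
\[
C\eps\cdot a^22^a\cdot a2^{2.97a}\,mn=Ca^32^{-0.03a}mn .
\]
Hence, if $a$ is large enough, the rotations can be chosen so that
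\begin{equation}\label{ehalf}
\sum_iw_\cA(P_i)\,w_\cB(Q_i)\le\tfrac12mn .
\end{equation}
From now on $a$ is an absolute constant.

The complements of $\bigcup_iP_i$ and of $\bigcup_iQ_i$ are connected. They have $r+1$ boundary components and genus $g-2g_0\le C_a$, and their weights for $\cA$ and $\cB$, respectively, are at most $C_am$ and $C_an$. So there is a homeomorphism fixing $\partial S$ that takes each $Q_i$ to $P_i$, and we may assume that the two systems meet each $\partial P_i$ in distinct points.

We now correct this homeomorphism inside each $P_i$, by the definition of $\Phi$, and in the complement, by Lemma~\ref{Lbase}. All these corrections fix the boundaries, so they fit together. By \eqref{ehalf},
\[
\crs(\cA,\cB)\le\bigl(\tfrac12\Phi(g-1)+C_a\bigr)mn .
\]
Thus $\Phi(g)\le\max\{\Phi(g-1),\,\tfrac12\Phi(g-1)+C_a\}$ for all large $g$, and the result follows.
\end{proof}

\subsection{Finishing the proof for all surfaces}\label{SSall}
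We use the planar case of Theorem~\ref{TA}, which is due to Matou\v{s}ek, Sedgwick, Tancer and Wagner \cite{MSTW16}: on a sphere with any number of holes, $\crs(\cA,\cB)\le C|\cA|\,|\cB|$ with an absolute constant $C$. They also reduce the non-orientable case to the orientable one by cutting along a curve. We include a version of that argument.

\begin{proof}[Proof of Theorem~\ref{TA}]
Suppose first that $S$ is orientable, of genus $g$. By Lemma~\ref{Lpiece}(i), there are pieces $P$ and $Q$ of genus $g$ with $w_\cA(P)\le m$ and $w_\cB(Q)\le n$. Their complements are connected and planar, with weights at most $2m$ and $2n$. Take $Q$ to $P$ by a homeomorphism fixing $\partial S$. Then use Proposition~\ref{PPhi} in $P$ and the planar theorem in its complement.

Now let $S$ be non-orientable, and fix an orientation of each boundary component. A neighbourhood of a spine for $\cA$ is a union of discs and bands, and its complement consists of collars of the boundary. The boundaries of the discs and bands form a connected trivalent graph $\Theta$, which crosses each arc at most twice. Orient the collars according to $\partial S$, and the discs and bands arbitrarily. The edges of $\Theta$ across which the orientations disagree form disjoint cycles.

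Add a minimal set of edges of $\Theta$ that connects these cycles, and reverse the orientation in a thin neighbourhood of the added edges. This merges the cycles into one simple closed curve $\gamma$, which crosses each arc at most $C$ times. The complement of $\gamma$ is oriented, compatibly with $\partial S$, and the orientation changes across $\gamma$. The complement is connected, since $S$ would otherwise be orientable.

Construct $\gamma'$ in the same way for $\cB$. The surfaces obtained by cutting along $\gamma$ and along $\gamma'$ have the same Euler characteristic, and its parity determines whether they have one or two new boundary components. So they are homeomorphic, compatibly with the orientations and the gluings, and a homeomorphism of $S$ fixing $\partial S$ takes $\gamma'$ to $\gamma$. Finally, cut along $\gamma$ and apply the orientable case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TN}]
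Choose a spanning forest of each graph. Its regular neighbourhood is a union of discs, outside which $G_i$ consists of $\beta(G_i)$ arcs. After applying a homeomorphism to one graph, we may assume that the discs of each graph are disjoint from the other graph and from its discs. Remove all the discs, apply Theorem~\ref{TA}, and extend the homeomorphism by the identity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CH}]
A Delaunay triangulation of a fine enough net of the surface has at most $C_sg$ edges, each of length at most $1$. Remove a very small disc around each vertex, and let $\cA$ consist of the truncated edges. Draw the map with a spanning tree inside one of these discs, so that its other $2g$ edges form an arc system $\cB$ outside the discs. The part of the drawing inside this disc can be made to have length at most $1$.

By Theorem~\ref{TA}, we may assume that $\cA$ and $\cB$ cross at most $C_sg^2$ times. Then $\cB$ is divided into at most $C_sg^2$ disjoint segments, each inside a truncated triangle. Within each triangle they can be redrawn disjointly, each with bounded length.
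\end{proof}

\subsection{Further remarks}

\begin{remark}\label{Rsharp}
The order $g^2$ in Corollary~\ref{CH} is optimal. Take a unicellular map of genus $g$ whose graph is an expander of bounded degree; such maps exist because every $4$-edge-connected graph with even Betti number has a unicellular embedding \cite{Xuo79}. Take a hyperbolic surface made of a chain of isometric two-holed tori, closed off at both ends. It contains order $g$ disjoint collars of fixed width, each with genus at least $g/3$ on both sides.

Suppose that the map crosses a core curve of such a collar $k$ times. Each side then contains at least $cg-Ck$ vertices, for some constant $c>0$, because the map and the curve carry the homology of that side. By expansion, $k$ is at least of order $g$. Integrating over the curves parallel to the cores gives a total length of order at least $g^2$.
\end{remark}

\begin{remark}
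Theorem~\ref{TA} also holds when the two systems contain closed curves, as allowed in \cite{MSTW16}. Remove a small disc centred on each closed curve and disjoint from all the other curves. This turns the curve into an arc, and the constant does not depend on the number of holes.
\end{remark}

\begin{remark}
The constant $1.01$ in Proposition~\ref{Pshort} could be replaced by any number below $\frac32\ln2=1.039\ldots$, but the proof of Proposition~\ref{PPhi} needs this much precision. In particular, the usual bound of $(2+o(1))\log_2g$ on the girth of a cubic graph, which is off by a factor of $2$ for our purpose, would not be enough. The constant that we obtain in Theorem~\ref{TN} is very large.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ADDJS93}
I. Alth\"ofer, G. Das, D. Dobkin, D. Joseph and J. Soares,
On sparse spanners of weighted graphs.
\emph{Discrete Comput. Geom.} \textbf{9} (1993), 81--100.

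\bibitem{AB01}
D. Archdeacon and C. P. Bonnington,
Two maps on one surface.
\emph{J. Graph Theory} \textbf{36} (2001), 198--216.

\bibitem{Bus92}
P. Buser,
\emph{Geometry and Spectra of Compact Riemann Surfaces}.
Birkh\"auser, Boston, 1992.

\bibitem{CHM15}
\'E. Colin de Verdi\`ere, A. Hubard and A. de Mesmay,
Discrete systolic inequalities and decompositions of triangulated surfaces.
\emph{Discrete Comput. Geom.} \textbf{53} (2015), 587--620.

\bibitem{DM10}
Z. Dvo\v{r}\'ak and B. Mohar,
Spectral radius of finite and infinite planar graphs and of graphs of bounded genus.
\emph{J. Combin. Theory Ser. B} \textbf{100} (2010), 729--739.

\bibitem{FHM24}
N. Fuladi, A. Hubard and A. de Mesmay,
Short topological decompositions of non-orientable surfaces.
\emph{Discrete Comput. Geom.} \textbf{72} (2024).

\bibitem{GHR18}
J. Geelen, T. Huynh and R. B. Richter,
Explicit bounds for graph minors.
\emph{J. Combin. Theory Ser. B} \textbf{132} (2018), 80--106.

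\bibitem{GPY11}
L. Guth, H. Parlier and R. Young,
Pants decompositions of random surfaces.
\emph{Geom. Funct. Anal.} \textbf{21} (2011), 1069--1090.

\bibitem{Hay06}
T. P. Hayes,
A simple condition implying rapid mixing of single-site dynamics on spin systems.
\emph{Proc. 47th IEEE Symposium on Foundations of Computer Science} (2006), 39--46.

\bibitem{JL}
S. Janson and B. Louf,
Unicellular maps vs hyperbolic surfaces in large genus: simple closed curves.
\texttt{arXiv}:2111.11903.

\bibitem{LPVV01}
F. Lazarus, M. Pocchiola, G. Vegter and A. Verroust,
Computing a canonical polygonal schema of an orientable triangulated surface.
\emph{Proc. 17th Symposium on Computational Geometry} (2001), 80--89.

\bibitem{MSTW16}
J. Matou\v{s}ek, E. Sedgwick, M. Tancer and U. Wagner,
Untangling two systems of noncrossing curves.
\emph{Israel J. Math.} \textbf{212} (2016), 37--79.

\bibitem{MP19}
M. Mirzakhani and B. Petri,
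Lengths of closed geodesics on random surfaces of large genus.
\emph{Comment. Math. Helv.} \textbf{94} (2019), 869--889.

\bibitem{Neg01}
S. Negami,
Crossing numbers of graph embedding pairs on closed surfaces.
\emph{J. Graph Theory} \textbf{36} (2001), 8--23.

\bibitem{Par26}
H. Parlier,
The full length of short pants.
\texttt{arXiv}:2611.12473.

\bibitem{RS05}
R. B. Richter and G. Salazar,
Two maps with large representativity on one surface.
\emph{J. Graph Theory} \textbf{50} (2005), 234--245.

\bibitem{Xuo79}
N. H. Xuong,
Upper-embeddable graphs and related topics.
\emph{J. Combin. Theory Ser. B} \textbf{26} (1979), 226--232.

\end{thebibliography}

\end{document}
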